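# Admissible confidence sets that dominate the usual confidence sphere for a normal mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns confidence sets for a $p$-variate normal mean with unknown scale, $p\ge3$. We give a set in closed form that has larger coverage probability than the usual $F$-sphere at every parameter value and smaller volume at every sample point. It is also admissible among all confidence procedures, even when volume is replaced by expected volume. The construction covers every number of residual degrees of freedom and every confidence level of at least $1/2$. For known scale we obtain such sets at every level, and we show that a proper Bayes set dominating the usual sphere exists if and only if $p\ge5$. The results for unknown scale extend to regression with nuisance coefficients.

## 1. Introduction

Let
$$X\sim N_p(\theta,\eta^{-1}I),\qquad U\sim N_n(0,\eta^{-1}I)\tag{1.1}$$
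be independent, with $\theta$ and $\eta$ unknown, $p\ge3$ and $n\ge1$. Put $S=\|U\|^2$ and $N=p+n$. The usual $1-\alpha$ confidence set is
$$C_0=\{\theta:\|X-\theta\|^2\le cS\},\qquad c=(p/n)F_{p,n,\alpha}.\tag{1.2}$$
We look for a set that is better than $C_0$ in both coverage and volume and that cannot be improved further. With $T=S+\|X-\theta\|^2$, our candidates are
$$C=\bigl\{\theta:\ T\,(AT+\|\theta\|^2)^\gamma\le(1+c)\,S\,(BS+\|X\|^2)^\gamma\bigr\},\tag{1.3}$$
where $A,B,\gamma>0$. Throughout,
$$q=1+c,\qquad \kappa=c/q,\qquad Q_1=AT+\|\theta\|^2,\qquad Q_2=BS+\|X\|^2 .$$

Section 2 defines admissibility and strong admissibility. Section 3 derives (1.3) as a Bayes equivariant set, with one prior on the maximal invariant for coverage and another for volume.

Section 4 shows by Blyth's (1951) method that (1.3) is admissible when $\gamma\ge(p-2)/(N+2)$, and gives explicit conditions for it to dominate $C_0$. In particular, for $\alpha\le1/2$ the choice
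$$\gamma=\frac{p-2}{N+2},\qquad A\ge\max\Bigl\{2,\Bigl(\frac{64p}{p-2}\Bigr)^2\kappa\Bigr\},\qquad B=qA-\gamma\Bigl\{1+\frac{(p+2-n)c}{2p}\Bigr\}\tag{1.4}$$
gives a strongly admissible set that dominates $C_0$.

Section 5 treats known scale. There we find strongly admissible dominating sets at every level, and prove that proper Bayes dominating sets exist exactly when $p\ge5$. Section 6 treats regression, and Section 7 lists what remains open. Most proofs are in the appendices.

For known scale, Stein (1962) argued that the usual sphere can be improved. Brown (1966) and Joshi (1967) proved this for $p\ge3$, and Joshi (1969) proved admissibility for $p\le2$. Explicit improvements are due to Hwang and Casella (1982, 1984), Shinozaki (1989) and Tseng and Brown (1997). We know of no proof that any of these is admissible. The closest work is that of Faith (1976), who studied Bayes sets for multivariate $t$ priors. According to the survey of Casella and Hwang (2012), on which we rely, he established domination only for $p=3$ and $p=5$. For unknown scale, Leeb and Kabaila (2017) proved admissibility of $C_0$ for $p\le2$ and listed the partial and numerical results for $p\ge3$.

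Our subject is improvement by an *admissible* set, the step that Strawderman (1971, 1972) took in point estimation. The approach comes from Maruyama and Strawderman (2020). They minimized average risk over the maximal invariant and used slowly varying Blyth sequences to prove admissibility among equivariant point estimators. Maruyama and Strawderman (2021, 2023) later removed the equivariance restriction for hierarchical normal priors. None of these papers treats confidence sets.

## 2. Admissibility of confidence procedures

Following Joshi (1969), a confidence procedure is a measurable function $\phi(x,u,\theta)\in[0,1]$, and a set is identified with its indicator. The coverage probability and volume are
$$P_\phi(\theta,\eta)=E\,\phi(X,U,\theta),\qquad v_\phi(x,u)=\int\phi(x,u,\theta)\,d\theta .$$
Consider the conditions
$$P_\phi\ge P_C\quad\text{for all }(\theta,\eta),\tag{2.1}$$
$$v_\phi\le v_C\quad\text{almost everywhere},\tag{2.2}$$
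$$E\,v_\phi\le E\,v_C\quad\text{for all }(\theta,\eta).\tag{2.3}$$
A set $C$ is *admissible* if (2.1) and (2.2) force $\phi=1_C$ almost everywhere. It is *strongly admissible* if (2.1) and (2.3) do so. Null sets must be ignored, since adding one point to a confidence set costs no volume.

We say that $C$ *dominates* $C_0$ if $P_C>P_{C_0}$ at every parameter value and $v_C<v_{C_0}$ at every sample point with $S>0$. A *Bayes set* for a prior is a region of highest posterior density for $\theta$; its threshold may depend on the data.

We use the following form of Blyth's method. Integrals are over the data and $\theta$, and $f_-=\max(-f,0)$.

**Lemma 2.1.** *Let $C=\{k\ge m\}$, where $k\ne m$ almost everywhere. Let $\operatorname{sg}=1$ on $C$ and $\operatorname{sg}=-1$ elsewhere. Suppose that nonnegative functions $k_i\to k$ and $m_i\to m$ satisfy*

- **BL.1** $\ \int k_i<\infty$ *and* $\int1_Cm_i<\infty$;
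- **BL.2** $\ \mathcal R_i=\int\{\operatorname{sg}\cdot(k_i-m_i)\}_-\to0$.

*If $\int\phi k_i\ge\int1_Ck_i$ and $\int\phi m_i\le\int1_Cm_i$ for every $i$, then $\phi=1_C$ almost everywhere.*

*Proof.* See Appendix A. ∎

## 3. Bayes equivariant confidence sets

Call $\phi$ equivariant if it depends on $u$ only through $s=\|u\|^2$ and is unchanged when $(x,u,\theta)$ is multiplied by a positive number. Then $P_\phi$ and $\eta^{p/2}E\,v_\phi$ depend only on $\mu=\eta^{1/2}\theta$. For nonnegative $\bar\pi_1,\bar\pi_2$, define the Bayes equivariant risk
$$\int\eta^{p/2}E[v_\phi]\,\bar\pi_2(\|\mu\|^2)\,d\mu-\int P_\phi\,\bar\pi_1(\|\mu\|^2)\,d\mu .\tag{3.1}$$
The joint priors $\eta^{-1}\eta^{p/2}\bar\pi_j(\eta\|\theta\|^2)$ give the functions
$$k=\int\eta^{(N+p)/2-1}e^{-\eta T/2}\bar\pi_1(\eta\|\theta\|^2)\,d\eta,\qquad 
m=\iint\eta^{(N+2p)/2-1}e^{-\eta T/2}\bar\pi_2(\eta\|\theta\|^2)\,d\theta\,d\eta .$$

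**Theorem 3.1.**

1. *If both $\bar\pi_j(\|\mu\|^2)$ are integrable, then $\{k\ge m\}$ minimizes (3.1) among equivariant procedures.*
2. *Let $B\ge1$ and $a=(N+p)/\{2(1+\gamma)\}$. Then $\{k\ge m\}$ is the set (1.3) when*
$$\bar\pi_1(\lambda)=\int_A^\infty\Bigl(1-\frac A\xi\Bigr)^{a-1}\xi^{-a\gamma-1}e^{-\lambda/(2\xi)}d\xi$$
*and $\bar\pi_2$ is a suitable multiple of*
$$\int_{B-1}^\infty\Bigl(1-\frac B{1+\xi}\Bigr)^{a-1}(1+\xi)^{p/2-a\gamma-1}\xi^{-p/2}e^{-\lambda/(2\xi)}d\xi .$$

*Proof.* See Appendix A. ∎

**Remark 3.1.** The prior $\bar\pi_1(\|\mu\|^2)$ decays like $\|\mu\|^{-2a\gamma}$, and $2a\gamma=p-2$ exactly when $\gamma=(p-2)/(N+2)$. So (1.4) corresponds to the harmonic tail, the boundary case in Maruyama and Strawderman (2020).

## 4. Admissible dominating sets through the Blyth method

**Theorem 4.1.** *Let $\gamma\ge(p-2)/(N+2)$. Then the set (1.3) is admissible. If $B\ge1$, it is strongly admissible.*

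*Proof.* See Appendix B. ∎

**Remark 4.1.** The invariant priors of Section 3 are improper in $\eta$. But (1.3) only compares $TQ_1^\gamma$ with $qSQ_2^\gamma$, so any decreasing function may be applied to both sides. Appendix B chooses one that makes the same set Bayes for two non-invariant priors, each indexed by a single real variable. One truncation then gives admissibility among all procedures. Non-invariant priors were used to justify invariant rules by Lehmann and Stein (1948), Kiefer and Schwartz (1965) and Leeb and Kabaila (2017).

For domination, put
$$D=qA+c-B,\qquad D_1=q\gamma+\frac{2c(1+\gamma)}p,\qquad D_2=\frac{c(2+n\gamma)}p,$$
$$\Delta=c^{-1}\min\{D-D_1,\ 2c-D+\gamma-D_2\}.\tag{4.1}$$
The two entries of the minimum have sum
$$c\{2(p-2)-(N+2)\gamma\}/p.\tag{4.2}$$

**Theorem 4.2.** *Suppose $0<\gamma\le\kappa$, $D<2c$, $\Delta>0$ and $A\ge(32/\Delta)^2\kappa$. Then (1.3) dominates $C_0$. This holds whenever $(X-\theta,U)$ is spherically symmetric with no atom at the origin.*

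*Proof.* See Appendix C. ∎

### 4.1. Two special cases

With $B$ as in (1.4) and any $\gamma\le\kappa$, the two entries in (4.1) are equal. Hence
$$\Delta=\frac{2(p-2)-(N+2)\gamma}{2p},\qquad D=c+\gamma+\gamma c\,\frac{p+2-n}{2p}<c+q\gamma\le2c .\tag{4.3}$$

**Corollary 4.1.** *For all $p\ge3$, $n\ge1$ and $\alpha\le1/2$, the set (1.3) with the constants (1.4) is strongly admissible and dominates $C_0$.*

*Proof.* The density of $\|X-\theta\|^2/S$ is proportional to $g(w)=w^{p/2-1}(1+w)^{-N/2}$, with mode $w_0=(p-2)/(n+2)$. For $0<t<w_0$,
$$\frac d{dt}\log\frac{g(w_0+t)}{g(w_0-t)}=\frac{n+2}{1-t^2/w_0^2}-\frac{n+2}{1-t^2/(1+w_0)^2}>0 .$$
So the median exceeds $w_0$. Thus $c\ge w_0$ and $\kappa\ge(p-2)/N>\gamma$. By (4.3), $\Delta=(p-2)/(2p)$ and $B>q(A-\kappa)>1$. Theorems 4.1 and 4.2 apply. ∎

**Corollary 4.2.** *Suppose $c>p/n$, and either $p\ge6$, or $p=5$ and $n\ge6$. Then some set (1.3) is proper Bayes, is strongly admissible and dominates $C_0$.*

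*Proof.* The assumptions allow $p/N<\gamma<\min\{\kappa,2(p-2)/(N+2)\}$. Take $B$ as in (1.4) and $A$ large. By (B.5), the prior has finite mass when $\gamma>p/N$. ∎

## 5. Known scale

Now let $X\sim N_p(\theta,I)$ and $C_0=\{\theta:\|X-\theta\|\le r\}$, with coverage $1-\alpha\in(0,1)$ and volume $v_0$. The definitions of Section 2 apply with $u$ and $\eta$ omitted. Bayes sets have the form
$$\{\theta:\pi(\theta)e^{-\|x-\theta\|^2/2}\ge m(x)\}.\tag{5.1}$$
With $Q(x)=A+\|x\|^2$ and $b>0$, consider
$$\pi(\theta)=Q(\theta)^{-b/2}\exp\Bigl\{-\frac{b^2}2\Bigl(1-\frac{r^2}{2p}\Bigr)\frac{\|\theta\|^2}{Q(\theta)^2}\Bigr\},\qquad 
m(x)=e^{-r^2/2}\,\frac{\Pr\{\chi^2_b\le Q(x)\}}{Q(x)^{b/2}} .\tag{5.2}$$

**Theorem 5.1.**

1. *If $\pi$ and $m$ are positive, continuous and spherically symmetric, and $\pi(\theta)=O(\|\theta\|^{2-p})$ at infinity, then (5.1) is admissible.*
2. *Under (5.2) with $b>p-2$, the set (5.1) is strongly admissible.*
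3. *Under (5.2) with $b<2(p-2)$, the set (5.1) dominates $C_0$ for all sufficiently large $A$.*

*Proof.* See Appendix D. ∎

The next result assumes neither symmetry nor smoothness.

**Theorem 5.2.** *Let $p\le4$, and let $\pi:\mathbb R^p\to(0,\infty)$ and $m:\mathbb R^p\to[0,\infty]$ be measurable. Suppose $\phi=1$ where the inequality in (5.1) is strict and $\phi=0$ where it fails. If $P_\phi\ge1-\alpha$ everywhere and $v_\phi\le v_0$ almost everywhere, then*
$$\inf_\theta\,(1+\|\theta\|)^p\,\pi(\theta)>0 .$$

*Proof.* See Appendix E. ∎

**Corollary 5.1.** *At every confidence level and for every $p\ge3$, the set given by (5.2) with $p-2<b<2(p-2)$ and $A$ large is strongly admissible and dominates $C_0$. A Bayes set for a positive proper prior density that dominates $C_0$ exists if and only if $p\ge5$.*

*Proof.* For $p\ge5$, take $p<b<2(p-2)$. For $p\le4$, the prior in Theorem 5.2 is not integrable. ∎

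We can also treat Faith's own sets in every dimension.

**Corollary 5.2.** *Let $p\ge3$, $r^2>p$ and $\Delta=(p-2)\min\{1,r^2/p-1\}/r^2$. If $A>(32/\Delta)^2r^2$, then*
$$\Bigl\{\theta:\|x-\theta\|^2\le r^2+(p-2)\log\frac{A+\|x\|^2}{A+\|\theta\|^2}\Bigr\}$$
*is admissible and dominates $C_0$.*

*Proof.* Admissibility is Part 1 of Theorem 5.1. Let $C_B$ be the displayed set with $A+\|x\|^2$ replaced by $B+\|x\|^2$. Apply Theorem 4.2 with $(c,\gamma,A,B)$ replaced by $(r^2,p-2,A,B)/n$. At $B=A$, the quantity (4.1) tends to the present $\Delta$ as $n\to\infty$. So the hypotheses hold for $B$ near $A$ and $n$ large.

Since $S/n\to1$, the indicators of these sets converge almost everywhere to that of $C_B$. By Fatou's lemma and bounded convergence, $C_B$ has volume at most $v_0$ and coverage at least $1-\alpha$. Coverage increases strictly with $B$, and so does any positive volume. Hence both inequalities are strict at $B=A$. ∎

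## 6. The regression model

Let $Y=Z_1\beta_1+Z_2\beta_2+\eta^{-1/2}\epsilon$, where the design has full column rank and $n\ge1$ residual degrees of freedom. The parameter of interest is $\beta_1\in\mathbb R^p$. Let $\tilde Z_1$ be the residual of $Z_1$ after projection on the columns of $Z_2$. An orthogonal transformation takes $Y$ to $(X,V,U)$, where
$$X=(\tilde Z_1^{\mathsf T}\tilde Z_1)^{1/2}\hat\beta_1,\qquad\theta=(\tilde Z_1^{\mathsf T}\tilde Z_1)^{1/2}\beta_1,$$
and $V$ has an unrestricted mean $\xi$. The set $C_0$ becomes the $F$-ellipsoid for $\beta_1$, and Theorem 4.2 applies for spherically symmetric errors.

**Theorem 6.1.** *For standard normal $\epsilon$, Theorem 4.1 remains true when competitors may depend on all of $Y$.*

*Proof.* Appendix B uses (2.1) and (2.3) only for
$$\eta\ge\eta_0=2\inf_{\tau>0}\{\tau^\gamma+\min(A,B)/\tau\}>0 .$$
For such $\eta$, average over $\xi\sim N(0,(\eta_0^{-1}-\eta^{-1})I)$. Then $V\sim N(0,\eta_0^{-1}I)$, independently of $(X,U)$. The average $\bar\phi$ of a competitor $\phi$ over this fixed law of $V$ therefore satisfies the required inequalities, and $\bar\phi=1_C$ almost everywhere. Since $0\le\phi\le1$, also $\phi=1_C$ almost everywhere. ∎

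## 7. Concluding remarks

For every $p\ge3$ the usual confidence sphere is dominated by a strongly admissible generalized Bayes set. With known scale, five is the least dimension in which a proper Bayes set can dominate it.

The constant in Theorem 4.2 is conservative, and the improvement guaranteed by (1.4) is numerically small. We have not found the least $A$ that works. For unknown scale, we have not treated levels below $1/2$ or proved an analogue of Theorem 5.2. Admissibility has been proved only under normality.

## Appendix A. Proofs of Lemma 2.1 and Theorem 3.1

*Lemma 2.1.* We have $\int(\phi-1_C)(k_i-m_i)\ge0$, all terms being finite, and $\phi-1_C=-|\phi-1_C|\operatorname{sg}$. Hence
$$\int|\phi-1_C|\,\{\operatorname{sg}\cdot(k_i-m_i)\}_+\le\mathcal R_i .$$
Fatou's lemma gives $\int|\phi-1_C|\,|k-m|=0$.

*Theorem 3.1.* [Part 1] Set $\eta=1$ in (3.1), divide $x$ and all mean vectors by $\sqrt s$, and rename $s$ as $\eta$. Then (3.1) becomes a positive multiple of $\iint\phi\,(m-k)\,dx\,d\theta$, evaluated at $s=1$. Minimize pointwise, and note that $k$ and $m$ are homogeneous of the same degree.

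[Part 2] In $k$, integrate over $\eta$ and put $y=A/\xi$. The identity
$$\int_0^1\frac{(1-y)^{a-1}y^{a\gamma-1}}{\{(1-y)s_1+ys_2\}^{a+a\gamma}}\,dy=\mathrm B(a,a\gamma)\,s_1^{-a}s_2^{-a\gamma},$$
with $s_1=T$ and $s_2=Q_1/A$, gives $k\propto(TQ_1^\gamma)^{-a}$. In $m$, integrate first over $\theta$. The same calculation with $y=B/(1+\xi)$ gives $m\propto(sQ_2^\gamma)^{-a}$. ∎

## Appendix B. Proof of Theorem 4.1

In Appendices B and D, $\lesssim$ hides constants that do not depend on $i$ or on the variables of integration.

### B.1. Preliminary inequalities

We use a truncation of the type in Brown and Hwang (1982). Let
$$\chi_i(\ell)=\min\{1,(1-\ell/i)_+\},\qquad w_i(\ell)=2/\max(\ell,2i).$$

**Lemma B.1.**

1. *Let $H_1,H_2\ge0$, not both zero, and $\delta=|\log(H_1/H_2)|$. Let $\operatorname{sg}=1$ if $e_1\le e_2$ and $\operatorname{sg}=-1$ otherwise. Then*
$$\{\operatorname{sg}\cdot(H_1e^{-e_1}-H_2e^{-e_2})\}_-\le|H_1-H_2|\,e^{-e_1}1\{|e_1-e_2|\le\delta\},\tag{B.1}$$
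$$|H_1-H_2|\min(\delta,1)\le8(\sqrt{H_1}-\sqrt{H_2})^2 .\tag{B.2}$$
2. *For $R_1,R_2>0$ and $\ell_j=2\log R_j$,*
$$\{\chi_i(\ell_1)-\chi_i(\ell_2)\}^2\le w_i^2(\ell_1)(\ell_1-\ell_2)^2\le4w_i^2(\ell_1)\frac{(R_1-R_2)^2}{R_1R_2}.\tag{B.3}$$
3. *The image of $dx\,d\theta$ under $(\|x\|^2,\|\theta\|^2,\|x-\theta\|^2)$ has density $\lesssim(\|\theta\|\,\|x-\theta\|)^{p-3}$.*

*Proof.* [Part 1] The left side of (B.1) vanishes unless $|e_1-e_2|<\delta$, and it is at most $|H_1-H_2|e^{-\max(e_1,e_2)}$. For (B.2), take $H_1\ge H_2$ and $z=\sqrt{H_2/H_1}$. Then $1-z^2\le2(1-z)$ and $\min\{2\log(1/z),1\}\le4(1-z)$.

[Part 2] For $\ell_1\le2i$, use the Lipschitz constant $1/i$. For $\ell_1>2i$, the difference vanishes unless $\ell_2<i$, and then $2|\ell_1-\ell_2|/\ell_1>1$. The second inequality holds because the logarithmic mean is at least the geometric mean.

[Part 3] By the Wishart Jacobian, the density is a multiple of $\{\|x\|^2\|\theta\|^2-(x^{\mathsf T}\theta)^2\}^{(p-3)/2}$. This Gram determinant is unchanged when $x$ is replaced by $x-\theta$. ∎

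### B.2. The sequence of priors

Let $H_i(\tau)=\chi_i^2(\log\tau)$ and
$$k_i=\int_0^\infty H_i(\tau)e^{-\tau^\gamma T-Q_1/\tau}\frac{d\tau}\tau,\qquad m_i=\int_0^\infty H_i(\tau)e^{-\tau^\gamma qs-Q_2/\tau}\frac{d\tau}\tau .\tag{B.4}$$
Substituting $\tau=\sigma Q_j$ shows that $k_i\uparrow F(TQ_1^\gamma)$ and $m_i\uparrow F(qsQ_2^\gamma)$, where
$$F(w)=\int_0^\infty e^{-\sigma^\gamma w-1/\sigma}\,\frac{d\sigma}\sigma$$
is strictly decreasing. So the limiting set is (1.3). Its boundary is null, because $TQ_1^\gamma$ is a nonconstant analytic function of $\theta$.

For fixed $\tau$, the exponential in $k_i$ is a multiple of the sampling density at $\eta=2(\tau^\gamma+A/\tau)$, times $e^{-\|\theta\|^2/\tau}$. Hence (2.1) gives $\int\phi k_i\ge\int1_Ck_i$. Moreover,
$$\int k_i\ \propto\ \int_0^{e^i}H_i(\tau)(\tau^\gamma+A/\tau)^{-N/2}\tau^{p/2-1}d\tau<\infty .\tag{B.5}$$

Clearly (2.2) gives $\int\phi m_i\le\int1_Cm_i$. If $B\ge1$, then (2.3) also gives it. Indeed, with $\eta=2(q\tau^\gamma+B/\tau)$ we have $\tau/2>1/\eta$. The exponential in $m_i$ is then a multiple of the marginal density of $(X,U)$ under $\theta\sim N_p(0,(\tau/2-1/\eta)I)$.

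Put $R_j=\sqrt{Q_j}$. The triangle inequality and $s\le T\le R_1^2/A$ give
$$|R_1-R_2|\le c_0\sqrt T,\qquad R_2\le c_1R_1,\tag{B.6}$$
with $c_0=1+\sqrt A+\sqrt B$ and $c_1=1+c_0/\sqrt A$. Thus $T\lesssim s$ on $C$, so $v_C\lesssim s^{p/2}$. Therefore $\int1_Cm_i$ is bounded by a multiple of the integral in (B.5) with $q\tau^\gamma+B/\tau$ in place of $\tau^\gamma+A/\tau$. This proves BL.1.

### B.3. Verification of BL.2

Substitute $\tau=\sigma Q_j$ in (B.4), move the negative part inside the integral over $\sigma$, and rescale $(x,u,\theta)$ by $\sigma^{-1/2}$. This gives
$$\mathcal R_i\le\int_0^\infty e^{-1/\sigma}\sigma^{-(N+p)/2-1}I_i(\sigma)\,d\sigma,$$
$$I_i(\sigma)=\int\bigl\{\operatorname{sg}\cdot(H_i(Q_1)e^{-e_1}-H_i(Q_2)e^{-e_2})\bigr\}_-\,dx\,du\,d\theta,$$
where $e_1=\omega T$, $\omega=R_1^{2\gamma}/\sigma$ and $e_2=qsR_2^{2\gamma}/\sigma$.

Use $(R_1,R_2,s,T)$ as coordinates. The map from $(\|x\|^2,\|\theta\|^2,\|x-\theta\|^2,s)$ to $(Q_1,Q_2,s,T)$ is linear and invertible. By Part 3 of Lemma B.1, the density is therefore
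$$\lesssim R_1^{p-2}R_2\,T^{(p-3)/2}s^{n/2-1}.$$
By (B.6) and $s\le T$,
$$T^{(p-3)/2}e^{-\omega T}\lesssim\omega^{-(p-3)/2}\,e^{-\omega T/4}\,e^{-\omega s/4}\,e^{-\omega(R_1-R_2)^2/(4c_0^2)} .$$

Apply (B.1) and integrate in the following order.

- For fixed $(R_1,R_2,s)$, the indicator confines $T$ to an interval of length $2\delta/\omega$. The $T$ integral is $\lesssim\min(\delta,1)/\omega$.
- The $s$ integral is $\lesssim\omega^{-n/2}$.
- By (B.2) and (B.3), the $R_2$ integral, including the factor $R_2|H_i(Q_1)-H_i(Q_2)|\min(\delta,1)$, is $\lesssim w_i^2(2\log R_1)\,R_1^{-1}\omega^{-3/2}$.

The integrand vanishes if both $R_j\le1$, and hence if $R_1<1/c_1$. Since $\gamma(N+2)\ge p-2$,
$$I_i(\sigma)\lesssim\sigma^{(N+2)/2}\int_{1/c_1}^\infty w_i^2(2\log R)\,R^{\,p-3-\gamma(N+2)}dR\lesssim\frac{\sigma^{(N+2)/2}}i .$$
Thus $\mathcal R_i\lesssim i^{-1}\int_0^\infty e^{-1/\sigma}\sigma^{-p/2}d\sigma\to0$, because $p\ge3$. Lemma 2.1 completes the proof. ∎

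## Appendix C. Proof of Theorem 4.2

### C.1. A comparison lemma

As in Hwang and Casella (1984), we differentiate along a path that starts at the usual set. Let $\mu$ be a measure on $\mathbb R^p$ with density $w(\|y\|^2)$. On an interval $I=[\rho_-,\rho_+]\subset(0,\infty)$ with interior point $\rho_0$, let $w>0$ and $\Psi$ be analytic. Suppose that on $I$,
$$0<K_-\le K:=-\Psi'\le K_+,\qquad J:=\{\log(w/K)\}',\quad|J|\le\bar J .$$
For $t\ge0$, put $E_0=\{\|y\|^2\le\rho_0\}$ and
$$E=\{\|y\|^2<\rho_-\}\cup\{\|y\|^2\in I,\ 2ty_1\le\Psi(\|y\|^2)\},$$
$$Y=\frac1p\Bigl\{\rho_++\frac{t\sqrt{\rho_+}}{K_-}\Bigl(1+\frac{2\rho_+\bar J}{p-1}\Bigr)\Bigr\}.$$

**Lemma C.1.** *Assume*
$$|\Psi(\rho_\pm)-\Psi(\rho_0)|>2t\sqrt{\rho_+}+|\Psi(\rho_0)|.\tag{C.1}$$

1. *If $\Psi(\rho_0)+t^2(1+2\bar JY)/K_-<0$, then $\mu(E)<\mu(E_0)$.*
2. *If $\Psi(\rho_0)+t^2(1/K_+-2\bar JY/K_-)>0$, then $\mu(E)>\mu(E_0)$.*

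*Proof.* The case $t=0$ is immediate. For $0<\tau\le t$, put
$$z(\rho)=\frac{\Psi(\rho)-(1-\tau^2/t^2)\Psi(\rho_0)}{2\tau},\qquad Z=(\rho-z^2)_+,\qquad\langle f\rangle=\int_{I\cap\{Z>0\}}f\,Z^{(p-3)/2}w\,d\rho .$$
Let $M(\tau)=\mu\{\|y\|^2\in I,\ y_1\le z(\|y\|^2)\}$. Then $M(t)-M(0+)=\mu(E)-\mu(E_0)$. Also $M$ is locally absolutely continuous, and $M'$ is a positive multiple of
$$\langle\partial_\tau z\rangle=\langle\Psi(\rho_0)/t^2-z/\tau\rangle .$$

By (C.1), $Z$ vanishes at both endpoints and $z$ changes sign, so $\langle1\rangle>0$. Integrate the derivative of $Z^{(p-1)/2}fw/K$ over $I$, using $z'=-K/(2\tau)$. The choices $f=1$ and $f=z$ give
$$\langle z/\tau\rangle=-\langle\Gamma\rangle,\qquad p\langle Z\rangle=(p-1)\langle\rho+\tau z\Gamma\rangle,\qquad\text{where }\ \Gamma=\frac1K\Bigl(1+\frac{2ZJ}{p-1}\Bigr).$$
The second identity yields $\langle Z\rangle/(p-1)\le Y\langle1\rangle$. Hence
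$$\frac1{K_+}-\frac{2\bar JY}{K_-}\le\frac{\langle\Gamma\rangle}{\langle1\rangle}\le\frac{1+2\bar JY}{K_-}.$$
By the first identity, $M'$ has the sign of $\langle\Psi(\rho_0)/t^2+\Gamma\rangle$. Both parts follow. ∎

We record some consequences of the hypotheses of Theorem 4.2. By (4.2), $\Delta<1$ and $2+n\gamma<2(p-1)$. Hence $D_2<2c$. Also $D_1<D<2c$ and $|B-qA|<c$.

Put $\varepsilon=\Delta/25<0.04$, $\lambda=1+\varepsilon$ and $\nu=\kappa/A$. Since $c/B\le\nu/(1-\nu)$,
$$\sqrt\nu\le0.8\varepsilon,\qquad\sqrt{c/B}\le0.8\varepsilon,\qquad\lambda^6\le1+7\varepsilon,\qquad\lambda^9\le1+11\varepsilon .$$
We also use $q\gamma\le c$ and $|\lambda^{\pm\gamma}-1|\le\gamma\varepsilon$.

### C.2. Volume

By homogeneity take $s=1$. Put $t=\|x\|$, $y=\theta-x$ and $\rho=\|y\|^2$, with the first axis along $x$. Let $L=B+t^2$ and $\omega=\{q/(1+\rho)\}^{1/\gamma}$. Then $\theta\in C$ if and only if
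$$2ty_1\le\Psi(\rho)=L\omega-A(1+\rho)-\rho-t^2 .$$
Take $w=1$, $\rho_0=c$ and $I=\{\rho:\lambda^{-1}\le\omega\le\lambda\}$. Then $\Psi(c)=-D$ and $0<\rho_-<\rho_+\le c\lambda$.

We first show that $C\subset E$. Let $\theta\in C$ and $\ell=\gamma^{-1}\log(T/q)\ge0$. Then $e^\ell\le Q_2/Q_1$, and
$$Q_2-Q_1\le c+\rho+2\sqrt\rho\,\|\theta\|,\qquad Q_1\ge\max\{AT,\,2\sqrt{AT}\,\|\theta\|\}.$$
Moreover $c/T\le\kappa$ and $\rho/T=1-e^{-\gamma\ell}/q\le\kappa(1+\ell)$. Hence
$$\ell\le\frac{c+\rho}{AT}+\sqrt{\frac\rho{AT}}\le(2\nu+\sqrt\nu)(1+\ell/2).$$
This forces $\ell<0.9\varepsilon<\log\lambda$, that is, $\rho<\rho_+$.

The left side of (C.1) is at least $L\varepsilon/\lambda>0.96\varepsilon L$. Since $2t\le L/\sqrt B$, the right side is at most $(0.8\sqrt\lambda+1.28\varepsilon)\varepsilon L<0.9\varepsilon L$. So (C.1) holds.

Next, $K=A+1+L\omega^{1+\gamma}/(q\gamma)$, so we may take
$$K_-=\frac L{q\gamma\lambda^2},\qquad\bar J=\frac{(1+\gamma)\lambda}{q\gamma}.$$
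Then
$$pY\le c\lambda+0.4\varepsilon\lambda^{5/2}(q\gamma+2c\lambda^2)\le c(\lambda+2\varepsilon)\le c\lambda^3 .$$
It follows that
$$\frac{t^2(1+2\bar JY)}{K_-}\le\lambda^6D_1\le D_1+14\varepsilon c<D_1+c\Delta\le D .$$
Part 1 of Lemma C.1 gives $v_C<v_{C_0}$.

### C.3. Coverage

Condition on $T$, and by homogeneity take $T=1$. Under spherical symmetry, $y=\theta-X$ has density proportional to $w(\rho)=(1-\rho)^{n/2-1}$ on $\rho=\|y\|^2<1$. The set $C_0$ covers $\theta$ exactly when $\rho\le\rho_0=\kappa$.

Put $t=\|\theta\|$, with the first axis along $\theta$. Let $L=A+t^2$ and $\omega=\{q(1-\rho)\}^{-1/\gamma}$. Then $\theta\in C$ if and only if
$$2ty_1\le\Psi(\rho)=B(1-\rho)+\rho+t^2-L\omega .$$
Take $I=\{\rho:\lambda^{-1}\le\omega\le\lambda\}\subset(0,1)$. Then $\rho_+\le\kappa\lambda$ and $\Psi(\kappa)=(2c-D)/q\in(0,2\kappa)$.

We have $\Psi(\rho)-\Psi(\kappa)=(B-1)(\kappa-\rho)+L(1-\omega)$. This is at least $L\varepsilon/\lambda-\kappa$ for $\rho\le\rho_-$, and at most $\kappa-L\varepsilon$ at $\rho_+$. Moreover,
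$$2t\sqrt{\rho_+}+3\kappa\le(0.8\sqrt\lambda+1.92\varepsilon)\varepsilon L<L\varepsilon/\lambda .$$
So (C.1) holds, and $C$ covers $\theta$ whenever $y\in E$.

Let $G=qL/\gamma\ge\varepsilon^{-2}$ and $K_1=(B-1)_++G$. Since $K=B-1+G\omega^{1+\gamma}$, we may take $K_-=\lambda^{-3}K_1$ and $K_+=\lambda^2K_1$. Also
$$-J=\frac1{1-\rho}\Bigl\{\frac{n-2}2+\Bigl(1+\frac1\gamma\Bigr)\frac{G\omega^{1+\gamma}}K\Bigr\},\qquad0<\frac{G\omega^{1+\gamma}}K\le\lambda .$$
As $1/(1-\rho)\le q\lambda$, we may take $\bar J=\lambda^3q(2+n\gamma)/(2\gamma)$. Then
$$pY\le\kappa\lambda+0.4\varepsilon\lambda^{7/2}(\gamma+2c\lambda^4)/q\le\kappa(\lambda+2\varepsilon)\le\kappa\lambda^3 .$$

With $\sigma=qt^2/(\gamma K_1)\in[0,1)$, the quantity in Part 2 of Lemma C.1 is at least
$$q^{-1}\{2c-D+\sigma(\gamma\lambda^{-2}-\lambda^9D_2)\}.$$
The expression in braces is affine in $\sigma$ and positive at $\sigma=0$. At $\sigma=1$ it is at least
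$$c\Delta-2\varepsilon\gamma-11\varepsilon D_2>c(\Delta-24\varepsilon)>0 .$$
Hence the conditional coverage of $C$ exceeds that of $C_0$ for every value of $T$. ∎

## Appendix D. Proof of Theorem 5.1

### D.1. Parts 1 and 2

For spherically symmetric functions $H_i\uparrow1$, apply Lemma 2.1 with
$$k_i=H_i(\theta)\pi(\theta)e^{-\|x-\theta\|^2/2},\qquad m_i=H_i(x)m(x).$$
Write $\zeta=\|x\|$ and $t=\|\theta\|$, and integrate first over $\|x-\theta\|^2\ge(\zeta-t)^2$. For each $(\zeta,t)$, equality in (5.1) occurs at no more than one value of $\|x-\theta\|^2$, so the boundary is null. Parts 1 and 3 of Lemma B.1 give
$$\mathcal R_i\lesssim\iint\pi(t)\,t^{p-2}\zeta\,\bigl\{\sqrt{H_i(t)}-\sqrt{H_i(\zeta)}\bigr\}^2e^{-(\zeta-t)^2/4}\,d\zeta\,dt .\tag{D.1}$$
We also have $\log^2\{Q(x)/Q(\theta)\}\le4(\zeta-t)^2/(\zeta t)$ for any $A>0$.

[Part 1] Take $H_i=\chi_i^2(\log Q)$ with $A=1$. It has compact support, so BL.1 holds. By (B.3) and (D.1),
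$$\mathcal R_i\lesssim\int_0^\infty\pi(t)\,t^{p-3}w_i^2(\log(1+t^2))\,dt\lesssim1/i .$$

[Part 2] The function $m$ in (5.2) is a multiple of $\int_0^1\xi^{b/2-1}e^{-\xi Q/2}d\xi$. Define $m_i$ by inserting the factor $1-e^{-i\xi}$, and put $H_i=m_i/m$. Each $e^{-\xi\|x\|^2/2}$ with $0<\xi<1$ is a multiple of a marginal density of $X$. So (2.3) gives $\int\phi m_i\le\int1_Cm_i$. For fixed $i$ we have $H_i=O(1/Q)$, and BL.1 follows from $b+2>p$.

Integration by parts in $\xi$ shows that $-d\log m_i/d\log Q$ lies in $[0,b/2+1]$, and the same is true of $m$. Hence $\sqrt{H_i}$ is Lipschitz in $\log Q$, uniformly in $i$. The integrand in (D.1) is thus
$$\lesssim\pi(t)\,t^{p-3}(\zeta-t)^2e^{-(\zeta-t)^2/4}.$$
This is integrable for $b>p-2$, so $\mathcal R_i\to0$ by dominated convergence.

### D.2. An expansion

Let $f_0$ be the $\chi^2_p$ density at $r^2$, and let $Z\sim N_p(0,I)$. For small $G\in\mathbb R^p$, symmetric $K$ and real $e$,
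$$\Pr\{(Z-G)^{\mathsf T}(I-K)(Z-G)\le r^2+e\}=1-\alpha+f_0\Bigl\{e+\frac{r^2}p(\operatorname{tr}K-\|G\|^2)\Bigr\}+O(\|G\|^4+\|K\|^2+e^2).\tag{D.2}$$
Indeed, the left side is smooth, even in $G$ and rotation invariant. Its leading terms are therefore multiples of $e$, $\operatorname{tr}K$ and $\|G\|^2$. The coefficients follow from the case of scalar $K$ and the noncentral $\chi^2$ distribution.

Now let $V$ be Lipschitz, let $W-V$ be bounded, and put
$$C_{V,W}(x)=\{\theta:\|x-\theta\|^2+2V(\theta)\le r^2+2W(x)\}.$$
On this set $\|x-\theta\|$ is bounded. Suppose that at a point $z$, uniformly for bounded $y$,
$$V(z+y)=V(z)+g^{\mathsf T}y+\tfrac12y^{\mathsf T}Hy+O(\epsilon^3),\qquad W(z+y)=V(z+y)+h+O(\epsilon^3),$$
where $g=O(\epsilon)$ and $h,H=O(\epsilon^2)$. Put $e=2h+\|g\|^2$.

Completing the square places $C_{V,W}(z)$, and also its version with strict inequality, between two ellipsoids. This gives
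$$\frac{\operatorname{vol}C_{V,W}(z)}{v_0}=1+\frac p{2r^2}\Bigl(e-\frac{r^2}p\operatorname{tr}H\Bigr)+O(\epsilon^3).\tag{D.3}$$
In the same way, $\{x:z\in C_{V,W}(x)\}$ lies between the ellipsoids
$$\{z+g+y:\ y^{\mathsf T}(I-H)y\le r^2+e\pm O(\epsilon^3)\}.\tag{D.4}$$

### D.3. Part 3

Take $V=-\log\pi$, $W=-\log m-r^2/2$ and $\epsilon=Q(z)^{-1/2}\le A^{-1/2}$. The assumptions of D.2 hold uniformly in $z$ and large $A$. Here $g$ and $H$ are the gradient and Hessian of $(b/2)\log Q$, and $e=r^2\|g\|^2/(2p)$.

By (D.2)–(D.4), the gain in coverage and the reduction in volume are each a positive multiple of
$$\operatorname{tr}H-\tfrac12\|g\|^2=\frac bQ\Bigl\{p-\Bigl(2+\frac b2\Bigr)\frac{\|z\|^2}Q\Bigr\}\ge b\Bigl(p-2-\frac b2\Bigr)\epsilon^2,$$
up to $O(\epsilon^3)$. Both are positive for every $z$ when $A$ is large. ∎

## Appendix E. Proof of Theorem 5.2

The proof adapts the barrier method for elliptic inequalities. On the null set of $x$ where $v_\phi>v_0$, redefine $\phi=0$ and $m=\infty$. Then $m>0$ everywhere. Put $V_0=-\log\pi$ and $W_0=-\log m-r^2/2$.

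### E.1. A bound on growth

Let $M_V(R)$ and $M_W(R)$ be the suprema of $V_0$ and $W_0$ over the ball of radius $R$ about the origin.

For each $x$, any set of volume greater than $v_0$ contains a point $\theta$ with $\phi(x,\theta)<1$. At such a point,
$$W_0(x)\le V_0(\theta)+\|x-\theta\|^2/2 .\tag{E.1}$$
Using a bounded set on which $V_0$ is bounded above, we get $M_W(R)<\infty$.

Choose $d$ with $\Pr(\|Z\|>d)<1-\alpha$. Each $\theta$ has a point $x$ within distance $d$ with $\phi(x,\theta)>0$. So
$$M_V(R)\le M_W(R+d)+r^2/2 .$$
For $R\ge d+2r$, apply (E.1) to a ball of radius $2r$ that lies in $\{\|\theta\|\le R-d\}$ and is as close as possible to $x$. This gives
$$M_W(R+d)\le M_V(R-d)+(2d+4r)^2/2 .$$
Hence $M_V$ and $M_W$ grow at most linearly.

### E.2. The barrier

Let $V$ be smooth and equal to $p\log R-R^{-1/2}$ at points of norm $R\ge1$. Let $g$ and $H$ be its gradient and Hessian. Put $W=V+h$, where $h$ is smooth and, for $R\ge1$,
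$$e=2h+\|g\|^2=\frac{r^2}p(\operatorname{tr}H+R^{-5/2}).$$
The expansion in D.2 applies with $\epsilon=1/R$. For $\varepsilon>0$, put $x'=x/(1+\varepsilon)$ and
$$V_\varepsilon(\theta)=(1+\varepsilon)V(\theta)+\frac\varepsilon2\|\theta\|^2,\qquad W_\varepsilon(x)=(1+\varepsilon)W(x')+\frac{\varepsilon\|x\|^2}{2(1+\varepsilon)}+\frac{\varepsilon r^2}2 .$$
Completing the square shows that the set defined by $(V_\varepsilon,W_\varepsilon)$ is $\tilde C(x)=C_{V,W}(x')$.

We claim that there are $R_0$ and $\varepsilon_0$ such that, for $\varepsilon\le\varepsilon_0$,
$$\operatorname{vol}\tilde C(x)>v_0\ \text{ if }\|x\|\ge R_0,\qquad P_{\tilde C}(\theta)<1-\alpha\ \text{ if }\|\theta\|\ge R_0 .\tag{E.2}$$
The first assertion follows from (D.3), whose right side is $1+\frac12R^{-5/2}+O(R^{-3})$ with $R=\|x'\|$. It also holds for the version of $\tilde C$ with strict inequality.

For the second, let $R=\|\theta\|$. By (D.4), $P_{\tilde C}(\theta)$ is at most the probability in (D.2) with
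$$G=\varepsilon\theta+(1+\varepsilon)g,\qquad I-K=(1+\varepsilon)^{-2}(I-H),$$
and with $e$ increased by $O(R^{-3})$. Direct calculation gives
$$\operatorname{tr}H=p(p-2)R^{-2}+\tfrac12(p-\tfrac52)R^{-5/2},\qquad\operatorname{tr}K=\operatorname{tr}H+2p\varepsilon+O(\varepsilon^2+R^{-4}),$$
$$\|G\|^2\ge\varepsilon^2R^2+2p\varepsilon+p^2R^{-2}+pR^{-5/2}.$$
So, when $\varepsilon R$ is small,
$$\frac{p\{P_{\tilde C}(\theta)-(1-\alpha)\}}{f_0r^2}\le\frac{p(p-4)}{R^2}-\frac32R^{-5/2}-\varepsilon^2R^2+O(R^{-3}+\varepsilon^2+\varepsilon^4R^4).$$
As $p\le4$, this is negative for $R\ge R_0$ and $\varepsilon R\le\delta_0$, provided $R_0$ is large and $\delta_0$ is small.

If instead $\varepsilon R>\delta_0$, then $\|G\|>\delta_0$. The ellipsoid lies in a ball about $G$ whose radius is arbitrarily close to $r$ when $R_0$ is large and $\varepsilon_0$ is small. The probability of such a ball decreases strictly with $\|G\|$, so it is less than $1-\alpha$. This proves (E.2).

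### E.3. Comparison

Let
$$\Lambda_\varepsilon=\max\{\sup(V_0-V_\varepsilon),\ \sup(W_0-W_\varepsilon)\}.$$
By E.1, this is finite and is approached along a convergent sequence of points.

Suppose $(V_0-V_\varepsilon)(\theta_j)\to\Lambda_\varepsilon$ with $\theta_j\to\theta$. Since $W_0\le W_\varepsilon+\Lambda_\varepsilon$, the condition $\phi(x,\theta_j)>0$ implies
$$\|x-\theta_j\|^2+2V_\varepsilon(\theta_j)\le r^2+2W_\varepsilon(x)+o(1).$$
Passing to the limit gives $P_{\tilde C}(\theta)\ge1-\alpha$. By (E.2), $\|\theta\|<R_0$.

Suppose instead $(W_0-W_\varepsilon)(x_j)\to\Lambda_\varepsilon$ with $x_j\to x$. Since $V_0\le V_\varepsilon+\Lambda_\varepsilon$, every $\theta$ that satisfies the inequality defining $\tilde C(x)$ strictly has $\phi(x_j,\theta)=1$ for large $j$. By Fatou's lemma these points have volume at most $v_0$. Hence $\|x\|<R_0$.

In either case, $\Lambda_\varepsilon\le\max\{M_V(R_0),M_W(R_0)\}+O(1)$, uniformly in $\varepsilon\le\varepsilon_0$. Letting $\varepsilon\to0$ gives $V_0\le V+O(1)$, which is the assertion. ∎

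## References

Blyth, C. R. (1951). On minimax statistical decision procedures and their admissibility. *Ann. Math. Statist.* **22**, 22–42.

Brown, L. D. (1966). On the admissibility of invariant estimators of one or more location parameters. *Ann. Math. Statist.* **37**, 1087–1136.

Brown, L. D. and Hwang, J. T. (1982). A unified admissibility proof. In *Statistical Decision Theory and Related Topics III*, Vol. 1, 205–230. Academic Press.

Casella, G. and Hwang, J. T. G. (2012). Shrinkage confidence procedures. *Statist. Sci.* **27**, 51–60.

Faith, R. E. (1976). Minimax Bayes set and point estimators of a multivariate normal mean. Technical report, University of Michigan.

Hwang, J. T. and Casella, G. (1982). Minimax confidence sets for the mean of a multivariate normal distribution. *Ann. Statist.* **10**, 868–881.

Hwang, J. T. and Casella, G. (1984). Improved set estimators for a multivariate normal mean. *Statist. Decisions*, Suppl. 1, 3–16.

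Joshi, V. M. (1967). Inadmissibility of the usual confidence sets for the mean of a multivariate normal population. *Ann. Math. Statist.* **38**, 1868–1875.

Joshi, V. M. (1969). Admissibility of the usual confidence sets for the mean of a univariate or bivariate normal population. *Ann. Math. Statist.* **40**, 1042–1067.

Kiefer, J. and Schwartz, R. (1965). Admissible Bayes character of $T^2$-, $R^2$-, and other fully invariant tests for classical multivariate normal problems. *Ann. Math. Statist.* **36**, 747–770.

Leeb, H. and Kabaila, P. (2017). Admissibility of the usual confidence set for the mean of a univariate or bivariate normal population: the unknown variance case. *J. R. Stat. Soc. B* **79**, 801–813.

Lehmann, E. L. and Stein, C. (1948). Most powerful tests of composite hypotheses. I. Normal distributions. *Ann. Math. Statist.* **19**, 495–516.

Maruyama, Y. and Strawderman, W. E. (2020). Admissible Bayes equivariant estimation of location vectors for spherically symmetric distributions with unknown scale. *Ann. Statist.* **48**, 1052–1071.

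Maruyama, Y. and Strawderman, W. E. (2021). Admissible estimators of a multivariate normal mean vector when the scale is unknown. *Biometrika* **108**, 997–1003.

Maruyama, Y. and Strawderman, W. E. (2023). On admissible estimation of a mean vector when the scale is unknown. *Bernoulli* **29**, 153–180.

Shinozaki, N. (1989). Improved confidence sets for the mean of a multivariate normal distribution. *Ann. Inst. Statist. Math.* **41**, 331–346.

Stein, C. (1962). Confidence sets for the mean of a multivariate normal distribution. *J. R. Stat. Soc. B* **24**, 265–296.

Strawderman, W. E. (1971). Proper Bayes minimax estimators of the multivariate normal mean. *Ann. Math. Statist.* **42**, 385–388.

Strawderman, W. E. (1972). On the existence of proper Bayes minimax estimators of the mean of a multivariate normal distribution. *Proc. Sixth Berkeley Symp.* **1**, 51–55.

Tseng, Y.-L. and Brown, L. D. (1997). Good exact confidence sets for a multivariate normal mean. *Ann. Statist.* **25**, 2228–2258.
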